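\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{obs}[teo]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\renewcommand{\epsilon}{\varepsilon}

\title[Expansive flows of three-manifolds and spheres]{Expansive Flows of Three-Manifolds and of the Spheres of Dimension Four and Five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed connected three-manifold, orientable or not, carries a smooth flow that is expansive in the sense of Komuro, has exactly two singular points, both hyperbolic, is ergodic for a smooth volume and has dense periodic orbits. The number two cannot be lowered in general. We also construct expansive flows on the spheres of dimension four and five. The latter has no singular points, so it is expansive in the sense of Bowen and Walters.
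\end{abstract}
\maketitle

\section*{Introduction}

Which closed manifolds carry an expansive flow? The answer depends on the definition. The one of Bowen and Walters \cite{BW} excludes singular points on a connected manifold, and in dimension three it restricts the topology severely: by a theorem of Paternain \cite{Pa}, the fundamental group must have exponential growth.

Komuro \cite{K} gave a definition that allows singular points. For a flow $\phi$, consider the curves $c_1(t)=\phi_t(x)$ and $c_2(t)=\phi_{h(t)}(y)$, where $h$ is an increasing homeomorphism of $\R$ with $h(0)=0$. We call them a $\delta$-\emph{pair} if $\dist(c_1(t),c_2(t))<\delta$ for all $t$. The flow is $k^*$-\emph{expansive} if for every $\epsilon>0$ there is $\delta>0$ such that each $\delta$-pair satisfies $c_2(t_0)=\phi_s(c_1(t_0))$ for some $t_0\in\R$ and $|s|<\epsilon$. In the absence of singular points the two definitions agree \cite{Oka}.

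Artigue determined the surfaces that admit $k^*$-expansive flows \cite{Ar1}. In \cite{Ar2} he used hyperbolic triangular billiards to obtain one on $\Sp^3$ that is transitive, has dense periodic orbits and has six singular points, all hyperbolic. He indicated that other polygons give some other circle bundles over $\Sp^2$. Further three-dimensional examples, for the weaker notion of singular cw-expansivity, appear in \cite{Ar3}. It was recently shown in \cite{PYYZ} that multi-singular hyperbolic sets are $k^*$-expansive, but this concerns invariant sets and not the whole manifold. In higher dimensions there are expansive flows that are not Anosov, namely the quasi-Anosov ones \cite{FR,Ro}. We know of no earlier example on a simply connected manifold of dimension greater than three.

Here we settle the problem in dimension three. Theorem \ref{teoA} says that \emph{every closed connected three-manifold carries a $C^\infty$ $k^*$-expansive flow with exactly two singular points, both hyperbolic, which is ergodic for a smooth volume and has dense periodic orbits}. On $\Sp^3$, and on many other manifolds, two is the least possible number of hyperbolic singular points. Theorem \ref{teoB} says that \emph{$\Sp^4$ and $\Sp^5$ also carry smooth $k^*$-expansive flows}, with two hyperbolic singular points and with none, respectively. In particular Paternain's theorem has no analogue in dimension five. For general manifolds of dimension at least four the problem remains open.

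The article is arranged as follows. In Section \ref{secTop} we present any three-manifold as a special filling of a pseudo-Anosov mapping torus. In Section \ref{secFlow} we smooth the suspension flow and carry out the filling by inserting an invariant circle with two saddles, modelled on the singular fibers of \cite{Ar2}. In Section \ref{secDyn} we prove that the resulting flow has the stated properties. Section \ref{secSph}, on the higher spheres, uses a different construction.

\section{The topology of the ambient manifold}
\label{secTop}

The goal of this section is Proposition \ref{propFill}. Making a monodromy pseudo-Anosov by stabilization is an idea of Colin and Honda \cite{CH}. We need a version that covers non-orientable pages and produces no twisting at the boundary.

\subsection{Open books}
Let $F$ be a compact connected surface with boundary and let $\theta$ be a homeomorphism of $F$ equal to the identity near $\partial F$. In the mapping torus of $\theta$, the circles $\{x\}\times\Sp^1$ with $x\in\partial F$ are the \emph{meridians}. Collapsing each of them to a point gives a closed manifold $M(F,\theta)$. Every closed connected three-manifold has this form; see \cite{Al} for the orientable case and \cite{BE} for the non-orientable one.

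The manifold does not change if $\theta$ is conjugated. Nor does it change under \emph{stabilization}, which attaches a band to $F$ and composes $\theta$ with a Dehn twist, of either sign, along a two-sided curve crossing the co-core once. Orientability is not needed for this. The band adds a sphere bundle summand whose sphere, swept out by the co-core, meets the curve once. The twist is an integral surgery on the curve, and it removes this summand.

Fix a manifold $M(F,\theta_0)$. After stabilizing, we may assume that $\partial F$ is connected and that the open book has two boundary summands equal to that of the figure-eight knot. Then $\theta_0$ is reducible and has infinite order. Let $F_1\subset F$ be the one-holed torus of one of these summands. Fix a pseudo-Anosov class $\psi$ of $F$, represented by a map that is the identity near $\partial F$ (see \cite{Pe}).

Take curves $e_1,e_2\subset F_1$ meeting once. Take disjoint arcs $a_1,a_2\subset F_1$, with endpoints on $\partial F$, such that $a_i$ meets $e_i$ once and misses the other curve. Attach a band at the endpoints of each $a_i$, so that the union of $F_1$, the bands and a collar of $\partial F$ is orientable, and orient this union. Let $F'$ be the new surface, $\ell_i$ the co-core of the $i$-th band, and $\alpha_i$ the closed curve formed by $a_i$ and the core. The endpoints of $a_1$ and $a_2$ alternate along $\partial F$. Hence $\partial F'$ is connected and the endpoints of $\ell_1$ and $\ell_2$ alternate along it. With $T$ denoting right-handed twists, put
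\[
 \mu=T_{\alpha_1}T_{\alpha_2}^{-1},\qquad \theta=\mu\,\psi^{-k}\theta_0\psi^{k}.
\]
For every $k$ we have $M(F',\theta)\cong M(F,\theta_0)$.

\subsection{The monodromy}
A multicurve \emph{cuts} a subsurface $Y$ if it cannot be isotoped off $Y$. For multicurves $\gamma,\gamma'$ cutting $Y$, let $d_Y(\gamma,\gamma')$ be the diameter of the union of their projections to the curve graph of $Y$. On an orientable surface there is a constant $C$ with the following properties; see \cite[Lemmas 2.3 and 6.2]{MM2} and \cite{Be}.
\begin{enumerate}
\item[(a)] If $\gamma$ and $\gamma'$ are disjoint, then $d_Y(\gamma,\gamma')\le C$.
\item[(b)] If $\partial Y$ cuts $Y'$, $\partial Y'$ cuts $Y$ and $\gamma$ cuts both, then $d_Y(\gamma,\partial Y')\le C$ or $d_{Y'}(\gamma,\partial Y)\le C$.
\item[(c)] Given $\gamma$ and $\gamma'$, only finitely many $Y$ have $d_Y(\gamma,\gamma')>C$.
\end{enumerate}
The next proof is a ping-pong argument of the kind used in \cite{CLM}.

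\begin{lemma}
\label{lemPA}
For large $k$ the class of $\theta$ is pseudo-Anosov.
\end{lemma}

\begin{proof}
By the Nielsen--Thurston classification (see \cite{Wu} for non-orientable surfaces), it suffices to show that $\theta$ has infinite order and preserves no essential multicurve. If $F$ is not orientable we check this in the orientation cover of $F'$, lifting all maps so that they fix the boundary. The curves $e_i,\alpha_i$ then lift to two disjoint copies of the same configuration, and what we say about them applies to each copy. Let $Y$ be the preimage of $F$, pushed into the interior. It is connected. Put $Y_j=\theta^j(Y)$, and note that $Y_1=\mu(Y)$.

The curve $e_i$ meets exactly one of the twisting curves, and meets it once. So, by \cite[Proposition 3.4]{FM}, every multicurve $\gamma$ that does not cut $Y$ satisfies
\begin{equation}\label{eqInt}
 i(\mu^{\pm1}\gamma,e_i)=i(\gamma,\alpha_i).
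\end{equation}
We have $i(\partial Y,\alpha_1)>0$, because $\alpha_1$ crosses once both $e_1\subset Y$ and the arc $\ell_1$, which misses $Y$. Hence $\mu^{\pm1}(\partial Y)$ cuts $Y$, and so $\partial Y_j$ cuts $Y_{j\pm1}$. Moreover every essential curve cuts $Y_0$ or $Y_1$. Otherwise, by \eqref{eqInt}, it would miss $Y$ and the $\alpha_i$, whose complement is a collar of the boundary.

Consider
\[
 L=d_{Y}(\partial Y_{-1},\partial Y_1)
 =d_Y\big(\theta_0^{-1}\psi^k\mu^{-1}\partial Y,\ \psi^k\mu\,\partial Y\big).
\]
The curve graph of $Y$ is Gromov hyperbolic \cite{MM1}, and the projections of $\psi^k\mu^{\pm1}\partial Y$ converge to the boundary point given by the attracting lamination of $\psi$ \cite{Kl}. The stabilizer of this lamination is virtually cyclic \cite{Iv}, so its elements of infinite order are pseudo-Anosov, and $\theta_0$ is not one of them. Therefore $L\to\infty$ as $k\to\infty$. Assume $L>4C$.

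We claim that for $j\ge1$ the multicurve $\partial Y_0$ cuts $Y_j$ and $d_{Y_j}(\partial Y_0,\partial Y_{j-1})\le C$. This is clear for $j=1$. If it holds for $j$, then $d_{Y_j}(\partial Y_0,\partial Y_{j+1})\ge L-C>C$. By (a), $\partial Y_0$ crosses $\partial Y_{j+1}$, and (b) gives the claim for $j+1$. In particular the $Y_j$ are distinct and $\theta$ has infinite order.

An invariant essential multicurve $\gamma$ would cut every $Y_j$. The numbers $d_{Y_j}(\gamma,\partial Y_{j-1})$ and $d_{Y_j}(\gamma,\partial Y_{j+1})$ would not depend on $j$, and their sum would be at least $L$. Reversing the indices if necessary, the first exceeds $2C$. The claim then gives $d_{Y_j}(\partial Y_0,\gamma)>C$ for all $j\ge1$, contradicting (c).
\end{proof}

\subsection{The filling}
Let $o$ be a fixed point, regular or singular, of a pseudo-Anosov homeomorphism, and suppose that each separatrix of $o$ is invariant. In the mapping torus, the suspended separatrices meet the boundary of a tube around the orbit of $o$ in parallel curves, the \emph{degeneracy curves}. The \emph{degenerate filling} at $o$ is obtained by removing the open tube and collapsing its boundary along circles parallel to these curves.

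\begin{prop}
\label{propFill}
Every closed connected three-manifold is homeomorphic to the degenerate filling, at such a point $o$, of the mapping torus of a pseudo-Anosov homeomorphism $f$ of a closed surface $\Sigma$, all of whose singularities have at least three prongs.
\end{prop}

\begin{proof}
Take $\theta$ as in Lemma \ref{lemPA}. Collapse $\partial F'$ to a point $o$, obtaining $\Sigma$, and let $f$ be the pseudo-Anosov representative. Only $o$ might have one prong. Let $p\ge1$ be its number of prongs, so that its cone angle $p\pi$ is divided into $2p$ quadrants. We refine the argument of \cite[Proposition 3.1]{HKM}.

In the universal cover of $F'$ fix a boundary line $B_0$. Lift $\theta$ so that it fixes $B_0$ pointwise, and lift $f$ accordingly. Each boundary line corresponds to a cone point of the completed flat metric. Parametrize the directions at the point of $B_0$ by an angle $\omega\in\R$, with the separatrices at $\frac\pi2\Z$. Then $f$ acts by $\omega\mapsto g(\omega)+j\pi$, where $j\in\Z$ and $g$ preserves each quadrant, moving its interior directions towards the horizontal side. The equality $j=0$ means that the separatrices are invariant and the meridians are parallel to the degeneracy curves. So we must prove that $j=0$ and $p\geq 2$.

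For a boundary line $B\ne B_0$, let $\omega(B)$ be the initial angle of the flat geodesic from the point of $B_0$ to the point of $B$. It is not in $\frac\pi2\Z$, since no saddle connection is horizontal or vertical. It is weakly monotone for the linear order of the lines $B$, and $\omega(\theta B)=g(\omega(B))+j\pi$. Thus the side to which $\theta$ moves $B$ is given by the sign of
\[
 g(\omega(B))+j\pi-\omega(B).
\]
This sign is constant if $j\neq0$, and depends only on the quadrant of $\omega(B)$ if $j=0$.

Now $\theta(\ell_1)=T_{\alpha_1}(\ell_1)$ and $\theta(\ell_2)=T_{\alpha_2}^{-1}(\ell_2)$. So $\theta$ moves $\ell_1$ strictly to the right at both ends, and $\ell_2$ strictly to the left at both ends. Five consecutive lifts of these arcs starting on $B_0$ end on lines $B_1<\dots<B_5$, which are moved alternately to one side and to the other. Hence $j=0$ and the $\omega(B_i)$ lie in five different quadrants. As $\omega(B_5)=\omega(B_1)+p\pi$, we get $2p\ge4$.
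\end{proof}

\section{The construction of the flow}
\label{secFlow}

Fix $f$ and $o$ as in Proposition \ref{propFill}. We first define a smooth vector field $X$ on the mapping torus $N$ of $f$, and then a vector field $Z$ on the degenerate filling $M$.

\subsection{A smooth suspension}
Let $s\colon N\to\R/\Z$ be the fibration and $e^\lambda$ the stretch factor of $f$. On the fiber over $s$, rescale the flat structure by $e^{\lambda s}$ horizontally and by $e^{-\lambda s}$ vertically, so that the gluing map is an isometry. In flat coordinates $\zeta=P+iQ$ centered on any orbit, the suspension flow is $\dot s=1$, $\dot P=\lambda P$, $\dot Q=-\lambda Q$.

Near each singular orbit, with $p\ge3$ prongs, we apply the slow-down of Gerber and Katok \cite{GK} (see also \cite[\S3]{Ve}). In each quadrant we replace the equations by
\begin{equation}\label{eqGK}
 \dot s=1,\qquad \dot P=\lambda\kappa(|\zeta|)P,\qquad \dot Q=-\lambda\kappa(|\zeta|)Q .
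\end{equation}
Here $\kappa$ is smooth and nondecreasing on $(0,\infty)$, with $\kappa(\rho)=(p\rho/2)^{2-4/p}$ near $0$ and $\kappa(\rho)=1$ for $\rho\ge\rho_0$. In the chart $z$ defined by $\zeta=\frac2pz^{p/2}$, near $z=0$, the field is $\dot z=\frac{2\lambda}p\bar z^{\,p-1}$ and $\kappa^{-1}|dP\,dQ|$ is the Euclidean area. So we obtain a $C^\infty$ vector field $X$ on $N$ that preserves the smooth positive density $\kappa^{-1}|dP\,dQ\,ds|$.

It is proved in \cite{GK} that, for small $\rho_0$, the return map of $X$ to a fiber is topologically conjugate to $f$ and is Bernoulli for the smooth area. If $\Sigma$ is not orientable, or if $f$ permutes singularities or separatrices, we apply this to a power of a lift to the orientation cover. In every case, \emph{$X$ is ergodic and its periodic orbits are countable and dense}.

We need a Lyapunov function in the sense of Lewowicz \cite{Le}. To nearby points $x,y$ of one fiber we assign $\zeta_1,\zeta_2\in\R^2$. Away from the singularities these are their flat coordinates. Near a singularity, choose closed quadrants containing $x$ and $y$, and put
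\[
 \zeta_1=(|P(x)|,|Q(x)|),\qquad \zeta_2=(\pm|P(y)|,\pm|Q(y)|).
\]
The first sign is $+$ exactly when the quadrants coincide or share a horizontal separatrix. The second is $+$ exactly when they coincide or share a vertical one. Write $\zeta_1-\zeta_2=(\Delta P,\Delta Q)$ and define
\[
 \Q=(\Delta P)^2-(\Delta Q)^2,\qquad D=|\zeta_1-\zeta_2|.
\]
These functions do not depend on the choices and are continuous, and $D=0$ only if $x=y$.

\begin{lemma}
\label{lemQ}
Let $x\neq y$ lie in one fiber, and suppose that their $X$-orbits are sufficiently close during a time interval $J$. Then $\Q$ is strictly increasing on $J$. It is negative if $J$ is unbounded above, and positive if $J$ is unbounded below.
\end{lemma}

\begin{proof}
The flow preserves the quadrants, and \eqref{eqGK} is symmetric under changes of sign of $P$ and $Q$. So $\zeta_1$ and $\zeta_2$ solve \eqref{eqGK} in the plane, with $\kappa=1$ away from the singular orbits. Putting $\kappa_i=\kappa(|\zeta_i|)$, we have
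\[
 \dot\Q=2\lambda\langle\kappa_1\zeta_1-\kappa_2\zeta_2,\zeta_1-\zeta_2\rangle
 =\lambda(\kappa_1+\kappa_2)D^2+\lambda(\kappa_1-\kappa_2)(|\zeta_1|^2-|\zeta_2|^2).
\]
The last term is nonnegative and $\max_i|\zeta_i|\ge D/2$. Hence $\dot\Q\ge\lambda\kappa(D/2)D^2>0$. If $\Q\ge0$ at some time, then soon afterwards $D^2\ge\Q$ is bounded away from zero, so $\Q$ grows at least linearly and $J$ is bounded above. The other assertion is symmetric.
\end{proof}

\subsection{The singular circle}
Since the separatrices of $o$ are invariant, a tube around its orbit is a product $\Delta\times\R/\Z$ with coordinates $(\zeta,s)$, where $\Delta$ is a flat cone. The curves $\{\zeta\}\times\R/\Z$ are parallel to the degeneracy curves. In a quadrant where $P,Q>0$, consider the circle $\gamma=\{P=Q=a\}$; it is the type of curve used in Goodman's surgery \cite{Go}. Choose $a$ so that $\kappa=1$ near $\gamma$ and so that \emph{no periodic orbit meets $\gamma$}. The second condition excludes only countably many values of $a$.

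Near $\gamma$ we use the coordinates
\[
 u=\frac1{2\lambda}\log\frac PQ,\qquad v=PQ-a^2,\qquad \nu=s-u\in\R/\Z .
\]
In them $X=\partial_u$ and the invariant density is $\lambda|du\,dv\,d\nu|$. For small $b>0$, we call $\{|u|,|v|\le3b\}$ the \emph{box}. Put $u+iv=Re^{i\beta}$.

Remove $\{R<b\}$ from $N$ and collapse each circle $\{(u,v)=\text{constant}\}$ of $\{R=b\}$ to a point. Call the result $M$, and let $\Gamma\subset M$ be the circle to which the torus collapses. The removed set is the product of $\R/\Z$ with a disc in $\Delta$, and the collapsed circles are of the form $\{\zeta\}\times\R/\Z$. Moving this disc to the center of $\Delta$ shows that $M$ is the degenerate filling. Near $\Gamma$ we use the chart $(w,\beta)$, where
\[
 w=\sqrt{2I}\,e^{2\pi i\nu}\in\C,\qquad I=(R^2-b^2)/2 .
\]
Homeomorphic three-manifolds are diffeomorphic, so $M$ is the given smooth manifold.

Take a smooth nondecreasing function $\chi$ on $[b^2,\infty)$ with $\chi(b^2)=0$, $\chi'(b^2)>0$ and $\chi=1$ on $[4b^2,\infty)$. Put $\Psi(u,v)=v\chi(u^2+v^2)$. Define $Z$ on $M\setminus\Gamma$ by $Z=X$ outside the box and, inside it, by
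\[
 \dot u=\Psi_v,\qquad\dot v=-\Psi_u,\qquad\dot\nu=0 .
\]
Notice that $Z=X$ for $R\ge2b$, and that $\Psi_v=\chi+2v^2\chi'>0$ for $R>b$.

\begin{prop}
\label{propZ}
The field $Z$ extends smoothly to $M$ and preserves a smooth positive density. It has exactly two singular points, both hyperbolic.
\end{prop}

\begin{proof}
We can write $\Psi=I\,k(I,\beta)$, where $k$ is smooth up to $I=0$ and $k(0,\beta)=k_0\sin\beta$ with $k_0=2b\chi'(b^2)>0$. As $du\wedge dv=dI\wedge d\beta$, the equations become $\dot I=\Psi_\beta$ and $\dot\beta=-\Psi_I$. That is,
\[
 \dot w=\tfrac12k_\beta\,w,\qquad \dot\beta=-k-Ik_I,\qquad\text{with } I=|w|^2/2 .
\]
This field is smooth at $w=0$. The invariant density $\lambda|dI\,d\beta\,d\nu|$ is a constant multiple of the Euclidean one in the chart $(w,\beta)$.

There are no singular points off $\Gamma$, and on $\Gamma$ we have $\dot\beta=-k_0\sin\beta$. At $\beta=0$ there is a singular point $\sigma_+$ with eigenvalues $k_0/2,\,k_0/2,\,-k_0$. At $\beta=\pi$ there is a singular point $\sigma_-$ with the opposite eigenvalues.
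\end{proof}

To compare $Z$ with $X$, consider the annulus $\mathcal S=\{v=0,\ |u|\le b\}\subset N$, with boundary circles $\gamma_\pm=\{v=0,\ u=\pm b\}$. Define $\Pi\colon M\setminus\Gamma\to N\setminus\mathcal S$ by
\[
 \Pi(u,v,\nu)=(u,\Psi(u,v),\nu)
\]
in the box, and by the identity elsewhere.

\begin{lemma}
\label{lemPi}
The map $\Pi$ is a diffeomorphism that carries $Z$ to a positive multiple of $X$. The image of a forward orbit of $Z$ is a complete forward orbit of $X$, unless the orbit converges to $\sigma_-$, in which case the image ends on $\gamma_-$. The same holds backwards, with $\sigma_+$ and $\gamma_+$. Every orbit not contained in $\Gamma$ has points outside the box.
\end{lemma}

\begin{proof}
For fixed $u$, the function $\Psi$ is strictly increasing in $v$ on $\{R>b\}$. It vanishes for $R=b$ and equals $v$ for $R\ge2b$. So $\Pi$ is a diffeomorphism. Since $u$ increases along $Z$, while $\Psi$ and $\nu$ are constant, $Z$ is carried to $\Psi_v\partial_u$. Orbits with $\Psi\ne0$ cross the box in finite time. Those with $\Psi=0$ lie in $\{v=0,\ u<-b\}$ and converge to $\sigma_-$, or lie in $\{v=0,\ u>b\}$ and come from $\sigma_+$.
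\end{proof}

\section{The dynamics of the flow}
\label{secDyn}

We can now prove the three-dimensional result. When discussing $\delta$-pairs, we write $o(1)$ for a quantity that tends to $0$ with $\delta$, uniformly in the pair and in time.

\begin{teo}
\label{teoA}
Every closed connected three-manifold, orientable or not, carries a $C^\infty$ flow $\phi$ such that:
\begin{enumerate}
\item $\phi$ is $k^*$-expansive;
\item $\phi$ has exactly two singular points, and both are hyperbolic;
\item $\phi$ preserves a smooth positive density and is ergodic for it, so that it is transitive;
\item the periodic orbits of $\phi$ are dense.
\end{enumerate}
\end{teo}

\begin{proof}
Let $\phi$ be the flow of $Z$. Item (2) and the invariant density are given by Proposition \ref{propZ}. The $X$-orbits that meet $\mathcal S$ are those that meet $\gamma$. They form a null set and none of them is periodic. By Lemma \ref{lemPi}, all the other orbits of $X$ correspond under $\Pi$ to orbits of $Z$. Thus $Z$ inherits ergodicity and density of periodic orbits from $X$.

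To prove (1), let $c_1,c_2$ be a $\delta$-pair with $\delta$ small. If one of the curves lies in $\Gamma$, the other stays in the box, so it also lies in $\Gamma$. This circle consists of two singular points and two connections, and for small $\delta$ both curves run over the same one of these four orbits. If it is a connection, then at the time $t_0$ when $c_1$ is at its midpoint we have $c_2(t_0)=\phi_{o(1)}(c_1(t_0))$. We may therefore assume that neither curve meets $\Gamma$, and put $\bar c_i=\Pi\circ c_i$.

\emph{The projected curves are close:} $\dist(\bar c_1(t),\bar c_2(t))=o(1)$. If $c_1(t)$ is outside $\{R<2b\}$, this follows from the uniform continuity of $\Pi$ away from $\Gamma$. Suppose that $c_1(t)$ is inside. The functions $u$ and $\Psi$ are continuous also on $\Gamma$, so only $\nu$ needs attention. Follow $c_1$, forwards or backwards, until it first reaches $R=2b$. Meanwhile $c_2$ stays in the box, so $\nu$ is constant along both curves. At the final time the two values of $\nu$ differ by $o(1)$, which proves the assertion.

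Slide $\bar c_2(t)$ along $X$, for a time $r(t)=o(1)$, to the fiber of $\bar c_1(t)$. Since $r$ is continuous and $\dot s=1$, we obtain two orbits of $X$ that are simultaneously in the same fiber. They are $o(1)$-close during the interval $J$ of $X$-time covered by $\bar c_1$.

\emph{These two orbits coincide.} Suppose not. If $J$ is unbounded above, then $\Q<0$ on $J$ by Lemma \ref{lemQ}. If $J$ is bounded above, then $c_1$ converges to $\sigma_-$. The curve $c_2$ remains near this hyperbolic point, so it converges to $\sigma_-$ too. Hence both $\bar c_1$ and $\bar c_2$ end on $\gamma_-$. At the right endpoint of $J$ we then have two distinct points of one fiber on the hyperbola $PQ=a^2$, with abscissas $P_1,P_2=ae^{-\lambda b}+o(1)$. For them
\[
 \left|\frac{\Delta Q}{\Delta P}\right|=\frac{a^2}{P_1P_2}>1 .
\]
So $\Q<0$ at this endpoint and, by monotonicity, on all of $J$. The same argument at the left end of $J$, with $\sigma_+$ and $P_i=ae^{\lambda b}+o(1)$, gives $\Q>0$ on $J$. This is a contradiction.

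Finally, choose $t_0$ with $c_1(t_0)$ outside the box. Near this point $\Pi$ is the identity and $Z=X$. Hence $c_2(t_0)=\phi_{-r(t_0)}(c_1(t_0))$ with $r(t_0)=o(1)$.
\end{proof}

\begin{cor}
Let $M$ be a closed connected three-manifold whose fundamental group does not have exponential growth, such as $\Sp^3$, a lens space, $\Sp^2\times\Sp^1$ or the three-torus. Among smooth $k^*$-expansive flows on $M$ whose singular points are all hyperbolic, the least number of singular points is exactly two.
\end{cor}

\begin{proof}
The number is even by the Poincar\'e--Hopf theorem, and it is not zero by \cite{Oka,Pa}. Theorem \ref{teoA} attains the value two.
\end{proof}

\section{The spheres of dimension four and five}
\label{secSph}

In this section $n\in\{4,5\}$ and $m=n-1$. We join an attractor to a repeller whose stable and unstable sets, respectively, are curves in a cross section. This is the mechanism of Franks and Robinson \cite{FR}, and the quarter turn in our gluing comes from Franks and Williams \cite{FW}. We place the attractor in the complement of a knot of Cappell and Shaneson \cite{CS}. For the analogous attractor in $\Sp^3$ see \cite{MZ}.

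\subsection{The attractor}
For $n=4$, let $A$ be the inverse of
\[
 \begin{pmatrix}0&1&0\\0&1&1\\1&0&5\end{pmatrix}.
\]
The displayed matrix has characteristic polynomial $x^3-6x^2+5x-1$, with a root in each of $(0,\frac12)$, $(\frac12,1)$ and $(5,6)$. For $n=5$, let $A$ be the companion matrix of $(x^2-1)^2-x$. This polynomial has a root in $(0.5,0.6)$, a root in $(1,1.5)$ and no negative root. By Descartes' rule it has no other positive root. The product of all the roots is $1$, so the other two are non-real and have modulus greater than $1$.

In both cases $A\in SL(m,\Z)$, and we can write $\R^m=E\oplus\C$, with coordinates $(v,w)$, so that the following holds. The matrix $A$ contracts the real axis of $\C$ by a positive factor and multiplies the imaginary axis by some $r\in(1,2)$. On $E$, which is $\R$ or $\C$, it is multiplication by $e^\Lambda$ with $\re\Lambda>0$.

Smale's DA construction \cite{Sm} deforms $A$ near $0$, along the lines parallel to the real axis, into a diffeomorphism $A'$ of the $m$-torus. The point $0$ becomes a source, and the complement of its basin is a hyperbolic attractor. The multiplier at $0$ along the real axis can be given any value greater than $1$. We take it to be $r$, so that near $0$ the map $A'$ is
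\[
 L(v,w)=(e^\Lambda v,\,rw).
\]

Let $K$ be the mapping torus of $A'$ minus an open tube around the orbit of $0$, with boundary transverse to the suspension flow. The flow enters $K$, and its maximal invariant set in $K$ is hyperbolic. Following orbits identifies $\partial K$ with
\[
 V=(\R^m\setminus\{0\})/L\cong\Sp^{m-1}\times\Sp^1 .
\]
The lines parallel to the real axis induce a foliation $\mathcal F$ of $V$.

\begin{lemma}
\label{lemLeaf}
If two orbits enter $K$ at $z_1,z_2\in V$ and afterwards remain $\delta$-close up to reparametrization, then $z_1$ and $z_2$ are joined by a segment of a leaf of $\mathcal F$ of length $o(1)$.
\end{lemma}

\begin{proof}
Sliding to a common fiber, as in Section \ref{secDyn}, gives two points of the torus whose forward $A'$-orbits are $o(1)$-close. Modulo the real axis, their difference is multiplied by the expanding part of $A$ at each step. So it is zero modulo the real axis.
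\end{proof}

\subsection{The gluing}
Put $\ell=\log r\in(0,1)$ and $\T=\{w=0\}\subset V$. Let $S$ be the unit sphere of $E$, which is two points or a circle. We use two systems of coordinates on $V$.
\begin{itemize}
\item On $\{v\ne0\}$, write $v=e^{\tau\Lambda}q$ and $w=r^\tau\eta$, with $(\tau,q,\eta)\in\R/\Z\times S\times\C$.
\item On $V\setminus\T$, write $w=e^{\ell\vartheta+i\varphi}$ and $v=e^{\vartheta\Lambda}\xi$, with $(\vartheta,\varphi,\xi)\in\R/\Z\times\R/2\pi\Z\times E$.
\end{itemize}
On the overlap, $\vartheta=\tau+\ell^{-1}\log|\eta|$, $\varphi=\arg\eta$ and $\xi=|\eta|^{-\Lambda/\ell}q$.

On the set
\[
 H=\{(x,y,q)\in\C\times\C\times S:\ |x|\le1,\ |y|\le1,\ |xy|\le\tfrac12\}
\]
consider the field $\dot x=x$, $\dot y=-y$, with $\dot q=0$ if $n=4$ and $\dot q=iq$ if $n=5$. Its maximal invariant set, which we also call $S$, consists of two hyperbolic saddles if $n=4$ and of one hyperbolic periodic orbit if $n=5$. Identify the entrance $\{|y|=1\}$ and the exit $\{|x|=1\}$ with $U=\{|\eta|\le\frac12\}\subset V$ by
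\[
 (\tau,q,\eta)=\Big(-\frac{\arg y}{2\pi},\,q,\,xy\Big)
 \quad\text{and}\quad
 (\tau,q,\eta)=\Big(\frac{\arg x}{2\pi},\,q,\,ixy\Big),
\]
respectively. Since $xy$ is constant along orbits, the passage through $H$ is the map of $U\setminus\T$ given by
\begin{equation}\label{eqPass}
 (\tau,q,\eta)\mapsto\Big(\tau+\frac{\arg\eta}{2\pi},\,q',\,i\eta\Big),
\end{equation}
where $q'=q$ if $n=4$ and $q'=e^{-i\log|\eta|}q$ if $n=5$. In the other coordinates it reads
\begin{equation}\label{eqG}
 G(\vartheta,\varphi,\xi)=\Big(\vartheta+\frac\varphi{2\pi},\ \varphi+\frac\pi2,\ G_0(\xi)\Big).
\end{equation}
Here $G_0$ is the identity if $n=4$, and a rotation by an angle depending only on $|\xi|$ if $n=5$. Extend $G_0$ to $E$ by letting this angle vanish for small $|\xi|$. Then \eqref{eqG} defines a diffeomorphism of $V\setminus\T$.

Glue $H$ to the flow box $(V\setminus\operatorname{int}U)\times[0,1]$ along their lateral boundaries, matching orbits, and identify the exit of the flow box with $V\setminus\operatorname{int}U$ through $G$. This gives a cobordism $W$ with a smooth vector field, whose entrance $V^-$ and exit $V^+$ are copies of $V$. An orbit entering at $z\notin\T$ exits at $G(z)$. Orbits entering at $\T$ converge to $S$, and orbits exiting at $\T$ come from $S$.

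Let $K^+$ be $K$, and let $K^-$ be a copy of $K$ with the flow reversed. Gluing along $V^\pm$ with the collars given by the flow, we obtain a smooth flow on the closed manifold
\[
 M_n=K^-\cup W\cup K^+ .
\]

\begin{prop}
The manifold $M_n$ is diffeomorphic to $\Sp^n$.
\end{prop}

\begin{proof}
Let $n=4$. The two saddles are not connected by any orbit, so $W$ splits into two elementary cobordisms. Thus $M_4$ is the union of two pieces, each obtained from $K$ by attaching a $2$-handle along a component of $\T$. Such a component is isotopic to $\{\mathrm{point}\}\times\Sp^1$ in $\Sp^2\times\Sp^1$. Hence each piece is the complement of a ball in one of the two Cappell--Shaneson spheres of $A^{-1}$. This matrix is $A_4$ in the notation of \cite{Gom}, and both of its spheres are diffeomorphic to $\Sp^4$; see \cite{Ak} and \cite[Examples 3.1(a)]{Gom}. So $M_4$ is a union of two balls, and it is $\Sp^4$ by Cerf's theorem \cite{Ce}.

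Let $n=5$. The characteristic polynomial of $A$ equals $-1$ at $1$, so $A-I$ and $\bigwedge^3A-I$ are invertible over $\Z$. The three numbers $t+t^{-1}$, with $t$ a product of two of the four eigenvalues, are the roots of the resolvent cubic $y^3+2y^2-4y-9$. Its value at $2$ is $\det(\bigwedge^2A-I)=-1$. Up to homotopy $K$ is a bundle over the circle with fiber a punctured four-torus. By the Wang sequence it has the homology of a circle. Since $A-I$ is onto, $\pi_1(K)$ is normally generated by the image of $\pi_1(\partial K)=\Z$.

Up to homotopy, $W$ is $V^+$ with $\{|x|\le1\}\times S$ attached along $\T$. On $\T$ we have $\tau=\arg x/2\pi$, so the circle $|x|=1$ generates $\pi_1(V^+)$. Hence $W$ is simply connected, and so is $M_5$ by van Kampen's theorem. Also, the boundary map from $H_2(K^+\cup W,K^+)=\Z$ to $H_1(K^+)=\Z$ is an isomorphism, which gives $H_2(K^+\cup W)=0$. Finally,
\[
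 H_2(M_5,K^+\cup W)=H_2(K,\partial K)=H^3(K)=0,
\]
so $H_2(M_5)=0$. A closed simply connected five-manifold with $H_2=0$ is diffeomorphic to $\Sp^5$ \cite{Ba}.
\end{proof}

\subsection{Expansivity}
The gluing was chosen so that $G(\mathcal F)$ and $\mathcal F$ meet locally at most once, uniformly up to $\T$.

\begin{lemma}
\label{lemG}
Let $z_1,z_2\in V\setminus\T$ be joined by a leaf segment of $\mathcal F$ of length less than $\delta$, and suppose that the same holds for $G(z_1)$ and $G(z_2)$. If $\delta$ is small enough, then $z_1=z_2$.
\end{lemma}

\begin{proof}
Lift $z_1,z_2$ to nearby points $(v,w_1),(v,w_2)$ in a fixed compact subset of $\R^m\setminus\{0\}$. Then $\im w_1=\im w_2$. We can choose bounded arguments $\varphi_j$ of $w_j$ with $\varphi_1-\varphi_2=o(1)$. Away from $\T$ this is clear. Near $\T$ it follows from \eqref{eqPass}, because $\tau(z_1)=\tau(z_2)$ and the points $G(z_j)$ are close.

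By \eqref{eqG}, the point $G(z_j)$ has a lift with second coordinate $i\,r^{\varphi_j/2\pi}w_j$. These two lifts are close. Away from $\T$ this holds by continuity. Near $\T$ it holds because their projections are close and so are their real $\tau$-coordinates, $\tau+\varphi_j/2\pi$. The lifts therefore lie on one line parallel to the real axis, which gives
\[
 r^{\varphi_1/2\pi}\re w_1=r^{\varphi_2/2\pi}\re w_2 .
\]

If $\im w_j=0$, then $\varphi_1=\varphi_2$ and so $w_1=w_2$. Otherwise $\varphi_1$ and $\varphi_2$ lie in one interval $(k\pi,(k+1)\pi)$, and $\re w_j=\im w_j\cot\varphi_j$. On this interval
\[
 \frac d{d\varphi}\big(r^{\varphi/2\pi}\cot\varphi\big)
 =\frac{r^{\varphi/2\pi}}{\sin^2\varphi}\Big(\frac{\ell}{2\pi}\sin\varphi\cos\varphi-1\Big)<0 .
\]
Again $\varphi_1=\varphi_2$ and $w_1=w_2$.
\end{proof}

\begin{teo}
\label{teoB}
The sphere $\Sp^4$ carries a $C^\infty$ $k^*$-expansive flow with exactly two singular points, both hyperbolic. The sphere $\Sp^5$ carries a $C^\infty$ flow without singular points that is expansive in the sense of Bowen and Walters.
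\end{teo}

\begin{proof}
Let $c_1,c_2$ be a $\delta$-pair of the flow $\phi$ on $M_n$, with $\delta$ small. The hypersurfaces $V^\pm$ are closed and transverse to the flow, and an orbit meets each of them at most once. If one of the two curves crosses $V^\pm$, then so does the other, at a nearby point.

If neither hypersurface is crossed, both curves lie in the maximal invariant set of the same piece $K^-$, $W$ or $K^+$. This set is either a pair of singular points or a hyperbolic set without singular points, and the flow is expansive on it \cite{Bo}.

Otherwise we apply Lemma \ref{lemLeaf} forwards in $K^+$ and backwards in $K^-$. On each hypersurface that is crossed, the two crossing points are joined by a leaf segment of length $o(1)$. If both hypersurfaces are crossed, the crossing points coincide by Lemma \ref{lemG}. If only one is crossed, the crossing points lie in $\T$, which a short leaf segment meets at most once, so they also coincide. At the time $t_0$ when $c_1$ crosses, we get $c_2(t_0)=\phi_{o(1)}(c_1(t_0))$.

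Thus $\phi$ is $k^*$-expansive. For $n=5$ it has no singular points, so it is expansive in the sense of Bowen and Walters by \cite{Oka}.
\end{proof}

We close with two comments on the limits of these results.

\begin{obs}
The Euler characteristic of $\Sp^4$ is $2$, so the number of hyperbolic singular points in Theorem \ref{teoB} is minimal. These flows are not transitive, and we do not know whether $\Sp^4$ or $\Sp^5$ carries a transitive $k^*$-expansive flow.
\end{obs}

\begin{obs}
We have not been able to decide whether every closed manifold of dimension at least four carries a $k^*$-expansive flow, even for the spheres $\Sp^n$ with $n\ge6$. The method of this section needs an expansive flow on $\Sp^{n-4}$ and a Cappell--Shaneson matrix of size $n-1$ with a single contracting eigenvalue, and these are not available in general.
\end{obs}

\end{document}
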